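# Pesin's entropy formula fails in class $C^1$, and the Hölder hypothesis is sharp

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct area-preserving $C^1$ diffeomorphisms of $\mathbb T^2$ that are topologically conjugate to any given minimal translation and have nonzero Lyapunov exponents almost everywhere. Hence Pesin's entropy formula is false in class $C^1$. It is also false in class $C^{1+\mathrm{Dini}}$. On every closed manifold of dimension at least three we find the exact threshold: the formula holds for all volume-preserving diffeomorphisms whose derivative has modulus of continuity $\omega$ if and only if $\omega$ is Hölder.

## 1. Introduction

Let $M$ be a closed manifold with a smooth probability volume $m$, and let $f$ be a $C^1$ diffeomorphism preserving $m$. Write $\lambda(x)$ for the largest Lyapunov exponent and $\chi(x)$ for the sum of the positive exponents, with multiplicity. Ruelle [Ru] proved that $h_\mu(f)\le\int\chi\,d\mu$ for every invariant probability $\mu$. Pesin [Pe] (see also Mañé [Ma]) proved that
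$$h_m(f)=\int\chi\,dm \tag{P}$$
when $Df$ is Hölder continuous. We settle the question of whether (P) holds for every $C^1$ volume-preserving diffeomorphism.

### Previous results

Below Hölder regularity, (P) has been proved under additional hypotheses.

- Tahzibi [Ta] proved it for $C^1$-generic area-preserving surface diffeomorphisms. Sun and Tian [ST] proved it under domination, and generically in every dimension. Domination is also assumed in [CCE] and in the recent $C^1$ and $C^{1+\mathrm{Dini}}$ Ledrappier–Young theorems [D1, D2].
- Tian [Ti] proved it under a nonuniform Hölder condition. Bruè, Colombo and Johansson [BCJ] proved it for flows of time-periodic $W^{1+\varepsilon,1}$ velocity fields.
- Liao and Yu [LY], and Bai, Lin and Tian [BLT], obtained entropy formulas without domination, assuming instead a continuous invariant splitting.

In the other direction, Pugh [Pu] and Bonatti, Crovisier and Shinohara [BCS] showed that the stable manifold theorem fails in class $C^1$. Pugh's example concerns a single orbit. The examples of [BCS], which include surfaces, are hyperbolic measures on adding machines inside nested attracting regions, so those maps do not preserve volume. To our knowledge, no volume-preserving $C^1$ counterexample to (P) was known in any dimension.

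### New results

A *modulus* is a continuous, nondecreasing, concave function $\omega$ on $[0,\infty)$ with $\omega(0)=0$ and $\omega(1)=1$. A map is $C^{1,\omega}$ if its derivative has modulus of continuity $O(\omega)$ in charts. Put
$$\Omega(s)=-\log\omega(e^{-s}),\qquad s\ge0.$$
This function is nondecreasing, and $0\le\Omega(s)\le s$. We call $\omega$ *Hölder* if $\omega(t)=O(t^\beta)$ as $t\to0$ for some $\beta>0$. Equivalently, $\liminf_{s\to\infty}\Omega(s)/s>0$.

On surfaces we use the condition
$$\int_1^\infty \Omega(s)\,s^{-2}\,ds<\infty. \tag{$*$}$$
It holds for the Dini moduli that equal $\exp(-|\log t|^\beta)$ near $0$, where $0<\beta<1$.

**Theorem A.** *Let $T$ be a minimal translation of $\mathbb T^2$. There is an area-preserving homeomorphism $H$ such that $f=HTH^{-1}$ is a $C^1$ diffeomorphism with nonzero Lyapunov exponents at Lebesgue-almost every point. One can take $f$ arbitrarily $C^1$-close to $T$. If the first coordinate of the translation vector is Diophantine and $\omega$ satisfies $(*)$, one can take $f\in C^{1,\omega}$.*

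Thus area is the unique invariant probability of $f$ and it is hyperbolic. Yet $f$ has zero topological entropy and no periodic points, and no two distinct points are asymptotic.

**Theorem B.** *Let $\dim M\ge3$ and let $\omega$ be a modulus. Then (P) holds for every volume-preserving $C^{1,\omega}$ diffeomorphism of $M$ if and only if $\omega$ is Hölder. If $\omega$ is not Hölder, there is such a diffeomorphism with $h_{\rm top}(f)=0<\int\chi\,dm$.*

The "if" part is Pesin's theorem; the converse is new.

**Theorem C.** *Let $M$ be a closed surface and let $\omega$ satisfy $(*)$. There is an area-preserving $C^{1,\omega}$ diffeomorphism of $M$ with $h_{\rm top}(f)=0<\int\chi\,dm$. If $M$ is oriented, then among $C^1$ diffeomorphisms preserving the area form, those violating (P) are dense outside the closure of the Anosov diffeomorphisms.*

We do not decide the case of surfaces with a non-Hölder modulus that violates $(*)$.

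The map in Theorem A is a composition of time-one maps of two divergence-free $C^1$ vector fields. So the theorem of [BCJ] does not extend to $W^{1,1}$, or even to $W^{1,\infty}$.

### Method

Theorem D below uses a mechanism of Bai, Lin and Tian [BLT, Lemmas 2.8 and 3.1]. To link orbit segments, they require domination only between selected times. Chords then follow the tangent cones from one selected time to the next, at a scale that depends on the gap between those times. This turns derivative growth into entropy.

We make this mechanism quantitative. Let $F$ be the sum of the Oseledets spaces with positive exponents, and let $E$ be the sum of the others. Write $\operatorname{co}(A)=\|A^{-1}\|^{-1}$ and $R(t)=\min\{s:\Omega(s)\ge t\}$. Note that $R(t)\ge t$.

**Theorem D.** *Let $f$ be a $C^{1,\omega}$ diffeomorphism and $\mu\ll m$ an invariant probability. Let $Y\subset\{\chi>0\}$ be a measurable set met by almost every orbit in $\{\chi>0\}$, with first return time $\tau$. Suppose that on $Y$ the angle between $E$ and $F$ is bounded below and $\|Df^\tau|_E\|\le\frac12\operatorname{co}(Df^\tau|_F)$. If $\int_YR(C\tau)\,d\mu<\infty$ for every $C>0$, then $h_\mu(f)=\int\chi\,d\mu$.*

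The integrability condition is automatic when $\tau$ is bounded. It is also automatic when $\omega$ is Hölder, by Kac's lemma. A counterexample must therefore link its orbit segments at scales whose logarithm is not integrable.

We build such links directly. Suppose that a segment of length comparable to $2^k$ has derivative $P$, and that the next segment undoes it. A rotation $R_\theta$ at the junction links the two expansions, since $\|P^{-1}R_\theta P\|\ge\|P\|^2\sin\theta$. We perform this rotation separately in many squares of side $r\approx e^{-C2^k}$. The cancellation is then destroyed for tangent vectors but survives for orbits. The modulus allows an angle of about $\omega(r)$, so the link costs about $2^{-k}\Omega(C2^k)$ in exponent. These costs are summable under $(*)$. In dimension at least three, only a sparse sequence of stages needs such small squares, which gives Theorem B.

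We also draw on other known ideas. Successive conjugations are due to Anosov and Katok [AK]. Small rotations along towers appear in the Bochi–Mañé theorem [Bo], where they lower the exponent. Exponents pass to a $C^1$ limit by semicontinuity as in [BCS]. The averaging in Lemma 5 is in the spirit of [AB, BXY].

## 2. Proof of Theorem D

We use the following proposition of Mañé [Ma]. Let $\mu\ll m$ be invariant and let $r:M\to(0,1)$ satisfy $\log r\in L^1(\mu)$. Put
$$S_n(x)=\{y:\operatorname{dist}(f^jy,f^jx)\le r(f^jx)\text{ for }0\le j\le n\}.$$
Then
$$h_\mu(f)\ge\int\limsup_{n\to\infty}-\tfrac1n\log m(S_n(x))\,d\mu(x). \tag{1}$$

Let $d=\dim M$ and $f_x=\exp_{fx}^{-1}\circ f\circ\exp_x$. There are $r_0\in(0,1)$ and $K\ge2$ such that, for $|v|\le r_0$,
$$\|Df_x(v)^{\pm1}\|\le K,\qquad \|Df_x(v)-Df_x(0)\|\le K\omega(|v|).$$
Let $b\ge1$ bound the norms of the projections $\pi^E,\pi^F$ of the splitting on $Y$. Fix $0<\varepsilon\le1/4$. For a large constant $C$, set $r=K^{-\tau}e^{-R(C\tau)}$ on $Y$ and $r=r_0$ elsewhere. Then $\log r\in L^1(\mu)$.

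For $x\in Y$ put $g_x=f_{f^{\tau-1}x}\circ\dots\circ f_x$ and $A=Dg_x(0)$. If $|v|\le r(x)$, the first $\tau$ iterates of $v$ have norm at most $e^{-R(C\tau)}\le r_0$. Telescoping gives, for $C$ large,
$$\|Dg_x(v)-A\|\le\tau K^\tau e^{-C\tau}\le\frac{\varepsilon}{2b}K^{-\tau}\le\frac{\varepsilon}{2b}\operatorname{co}(A|_F).$$

Let $A'$ be any average of these derivatives. Let $w=w_E+w_F$ lie in the cone $|w_E|\le|w_F|$. Then
$$|\pi^FA'w-Aw_F|\le\varepsilon|Aw_F|,\qquad |\pi^EA'w|\le(\tfrac12+\varepsilon)|Aw_F|. \tag{2}$$
So $A'$ maps nonzero vectors of the cone to nonzero vectors of the cone. This applies to tangent vectors and, by the mean value formula, to chords of the ball $|v|\le r(x)$.

Let $n$ be a return time of $x$ to $Y$, and let $G$ be the composition of the successive maps $g$ up to time $n$. Slice $\exp_x^{-1}S_n(x)$ by affine planes parallel to $F(x)$. On each slice $\pi^F\circ G$ is injective, because chords stay in the cones. Its image lies in the ball of radius $b$. By the first inequality in (2), its Jacobian is at least $(1-\varepsilon)^{dn}|\det Df^n|_{F(x)}|$. The area formula and Fubini's theorem give
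$$m(S_n(x))\le \mathrm{const}\cdot(1-\varepsilon)^{-dn}\,\big|\det Df^n|_{F(x)}\big|^{-1}.$$

Hence the integrand in (1) is at least $\chi(x)+d\log(1-\varepsilon)$ almost everywhere on $Y$. Since $S_{n+j}(x)\subset f^{-j}S_n(f^jx)$, this bound holds almost everywhere on $\{\chi>0\}$. Elsewhere it is trivial. Let $\varepsilon\to0$ and apply Ruelle's inequality. ∎

## 3. Tools for the constructions

From now on, $C$ denotes constants that depend only on the dimension and on the number $\alpha$ introduced in §3.2. We write $R_\theta$ for the rotation by angle $\theta$.

### 3.1. Local perturbations

For $A\in SL(2,\mathbb R)$, choose, in a Borel way, a unit vector $u(A)$ such that $Av=\|A\|u(A)$ for some unit vector $v$.

**Lemma 1.** *For $A,A'\in SL(2,\mathbb R)$,*
$$\|A'^{-1}R_\theta A\|\ge\|A'\|\,\|A\|\,\big|\det(R_\theta u(A),u(A'))\big|.$$

*Proof.* Let $v,v'$ be the corresponding unit vectors. The left side is at least $|\det(A'^{-1}R_\theta Av,v')|=|\det(R_\theta Av,A'v')|$. ∎

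**Lemma 2.** *Let $X_k$ be smooth divergence-free fields on $\mathbb T^d$, or on $\mathbb T\times\mathbb R^{d-1}$, with pairwise disjoint compact supports and time-one maps $\Psi_k$. Suppose that $\sum\varepsilon_k<\infty$, that $0<r_k\le1$, and that*
$$\|X_k\|_{C^1}\le\varepsilon_k\omega(r_k),\qquad\|D^2X_k\|_\infty\le\varepsilon_k\omega(r_k)/r_k .$$
*Then $\Psi_0\cdots\Psi_k$ converges in $C^1$ to the time-one map $\Psi$ of $\sum X_k$, and $\Psi$ is a volume-preserving $C^{1,\omega}$ diffeomorphism. If we only assume $\|X_k\|_{C^1}\le\varepsilon_k$, the same holds with $C^1$ in place of $C^{1,\omega}$. In both cases $\Psi\to\mathrm{id}$ in $C^1$ as $\sum\varepsilon_k\to0$.*

*Proof.* Concavity and monotonicity of $\omega$ give
$$\|DX_k(x)-DX_k(y)\|\le2\varepsilon_k\omega(r_k)\min(1,|x-y|/r_k)\le2\varepsilon_k\omega(|x-y|).$$
So $\sum X_k$ is divergence-free and $C^{1,\omega}$, or $C^1$ in the second case. Since the supports are disjoint, $\Psi_0\cdots\Psi_k$ is the time-one map of $X_0+\dots+X_k$. The claims follow from Gronwall's inequality for the flow and its variational equation, using $\omega(Kt)\le K\omega(t)$ for $K\ge1$. ∎

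**Model fields.** Let $Q=(0,1)^2$. For $0<\delta\le1/100$, its *core* is $Q_\delta=(2\delta,1-2\delta)^2$. Choose $\eta_\delta\in C_c^\infty(Q)$ equal to $1$ on $[\delta,1-\delta]^2$, with $\|\eta_\delta\|_{C^3}\le C\delta^{-3}$. For $\zeta\in Q$, let $Y_{\delta,\zeta}$ be the Hamiltonian field of $\eta_\delta(z)|z-\zeta|^2/2$, oriented counterclockwise. Then
$$\|Y_{\delta,\zeta}\|_{C^2}\le C\delta^{-3}.$$
For $0\le t\le\delta^3$, its time-$t$ map agrees on $Q_\delta$ with the rotation by angle $t$ about $\zeta$, because that rotation moves points of $Q$ by less than $\delta$.

### 3.2. Pairing towers

Let $T$ be a translation of $\mathbb T^p$ whose first coordinate $\alpha$ is irrational. For $0<\gamma<1$ put $J_\gamma=\{x:0<x_1<\gamma\}$. Let $N(\gamma)$ be the least $N$ such that any $N$ consecutive points of an orbit include a point of $J_\gamma$.

Write $\|\cdot\|_{\mathbb Z}$ for the distance to the nearest integer. If $\alpha$ is Diophantine, meaning $\|q\alpha\|_{\mathbb Z}\ge C^{-1}q^{-C}$ for all $q\ge1$, then
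$$N(\gamma)\le C\gamma^{-C}. \tag{3}$$
Indeed, Dirichlet's theorem gives $q\le2/\gamma$ with $\|q\alpha\|_{\mathbb Z}<\gamma/2$, and every $T^q$-orbit reaches $J_\gamma$ within $1+1/\|q\alpha\|_{\mathbb Z}$ steps.

A *tower system* is a finite family of pairs $(\Pi_i,a_i)$, where $\Pi_i$ is an open parallelepiped embedded in $\mathbb T^p$ and $a_i\ge1$, such that all the sets $T^j\Pi_i$, $0\le j\le a_i$, are pairwise disjoint. Its *base* is $B=\bigcup\Pi_i$, its *top* is $U=\bigcup T^{a_i}\Pi_i$, and its *mass* is $\rho=m(B)$. It has *width* $w\le1$ if each $\Pi_i$ contains a ball of radius $w$.

**Lemma 3.** *There is $C_*=C_*(p)\ge1$ with the following property. Take a tower system as above, a number $0<\delta\le1/100$, and an open parallelepiped $\Delta_*$ of diameter*
$$\sigma\le\frac{\delta\rho w}{C_*N(\delta\rho)}.$$
*Then there are finitely many translates $\Delta$ of $\Delta_*$, each with integers $0<a<b<c$ depending on $\Delta$, such that:*

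1. *all the sets $T^j\Delta$, $0\le j\le c$, are pairwise disjoint;*
2. *$\Delta\cup T^b\Delta\subset B$ and $T^a\Delta\cup T^c\Delta\subset U$;*
3. *$\frac12(1-4\delta)\rho\le\sum m(\Delta)\le\frac12\rho$.*

*Proof.* Put $J=J_{\delta\rho}$ and $N=N(\delta\rho)$. Cut each orbit into blocks, each starting at a visit to $J$ and ending just before the next visit. Within each block, pair the first visit to $B$ with the second, the third with the fourth, and so on. Let $B'$ be the set of first members of pairs.

An injective piecewise translation maps $B'$ onto the set of second members. Another maps the unpaired points into $J$, by sending each to the start of its block. Hence $m(B')\ge(\rho-\delta\rho)/2$.

For $x\in B'\cap\Pi_i$ with partner $T^bx\in\Pi_{i'}$, put $a=a_i$ and $c=b+a_{i'}$. The positive levels of the towers miss $B$. So $a<b$, and the segment $x,\dots,T^cx$ meets $B$ only at times $0$ and $b$. It meets $B'$ only at time $0$. Therefore the segments of distinct points of $B'$ are disjoint.

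Let
$$Z=\bigcup_{|j|\le N}T^j\Big(\partial J\cup\bigcup_i\partial\Pi_i\Big).$$
Membership in $B'$ and the integers $a,b,c$ are determined by the visits to $J$ and to the $\Pi_i$ at times $|j|\le N$. So they are constant on connected sets that miss $Z$. Tile $\mathbb R^p$ by translates of $\Delta_*$. Keep the tiles that lie in $(0,1)^p$, miss $Z$ and meet $B'$. These tiles lie in $B'$. They satisfy items 1 and 2, and hence the upper bound in item 3.

The kept tiles cover almost every point of $B'$ at distance more than $\sigma$ from $Z\cup\partial[0,1]^p$. The $\sigma$-neighbourhood of $\partial\Pi_i$ lies between the dilates of $\Pi_i$ by the factors $1\pm\sigma/w$ about the centre of an inscribed ball of radius $w$. Its measure is thus at most a dimensional constant times $(\sigma/w)m(\Pi_i)$. So the uncovered part of $B'$ has measure at most $C_*N\sigma/w\le\delta\rho$, for a suitable $C_*(p)$. This proves item 3. ∎

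### 3.3. Exponents in the limit

**Lemma 4.** *Let $f_k\to f$ in $C^1$ be volume-preserving diffeomorphisms of $\mathbb T^d$. Let $B_k$ be measurable sets with $m(B_k)\to0$, and let $a_k:B_k\to\mathbb N$ be measurable. Suppose that for each $k$ the points $f_k^jx$, with $x\in B_k$ and $0\le j<a_k(x)$, are all distinct, and that*
$$\int_{B_k}\log\|Df_k^{a_k(x)}(x)\|\,dm\ge\kappa.$$
*Then the top exponent of $f$ satisfies $\int\lambda\,dm\ge\kappa$.*

*Proof.* We average over block decompositions, as in [BLT, Lemma 6.1]. Let $K\ge1$ bound all $\|Df_k\|$, and fix $n$. For each residue $i$ modulo $n$, cut $[0,a)$ into blocks of length $n$ starting at times congruent to $i$, with fewer than $2n$ steps left over. Volume preservation gives $\log\|Df_k^n\|\ge0$. Averaging over $i$ therefore yields
$$\log\|Df_k^a(x)\|\le\frac1n\sum_{j=0}^{a-1}\log\|Df_k^n(f_k^jx)\|+2n\log K.$$
Take $a=a_k(x)$ and integrate over $B_k$. By the distinctness assumption,
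$$\kappa\le\frac1n\int\log\|Df_k^n\|\,dm+2n\,m(B_k)\log K.$$
Let $k\to\infty$ and then $n\to\infty$. ∎

## 4. Proof of Theorem A

The construction needs only that the first coordinate $\alpha$ of $T$ is irrational. Minimality is used in the last sentence of the proof.

We treat two cases together. In the *modulus case*, $\alpha$ is Diophantine and $\omega$ satisfies $(*)$. In the *$C^1$ case*, $\alpha$ is any irrational number and every factor $\omega(r_k)$ below is replaced by $1$.

Let $\delta_k=2^{-k}/100$, and let $L$ be a large integer. The constants $C$ do not depend on $k$ or $L$. We construct smooth area-preserving diffeomorphisms $H_k$, matrices $P_k\in SL(2,\mathbb R)$, and tower systems with base $B_k$, top $U_k$, mass $\rho_k$ and width $w_k$, such that
$$H_k=\mathrm{id}\ \text{ on }B_k,\qquad DH_k=P_k\ \text{ on }U_k. \tag{4}$$
Put $f_k=H_kTH_k^{-1}$.

### Step 1. The initial map

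Let $n=L^2$. Let $D$ be the disc with centre $(0,\frac12)$ and radius $s=\frac13\min_{1\le j\le2n}\|j\alpha\|_{\mathbb Z}$. The discs $T^jD$, $0\le j\le2n$, are disjoint.

Fix a smooth compactly supported area-preserving flow of the unit disc whose generator is $(x,-y)$ on the disc of radius $\frac12$. Rescale it to a flow $\varphi^t$ on $D$. Define
$$H_0=T^j\varphi^{\min(j,\,2n-j)/L}\,T^{-j}\quad\text{on }T^jD,\quad0\le j\le2n,$$
and $H_0=\mathrm{id}$ elsewhere. Then $T^{-1}f_0$ is a translated copy of $\varphi^{\pm1/L}$ on each $T^jD$ with $0\le j<2n$, and is the identity elsewhere. So $\operatorname{dist}_{C^1}(f_0,T)\le C/L$. Also $\operatorname{Lip}H_0\le e^{CL}$.

Take a single tower of height $n$, whose base is the square of side $se^{-L}/2$ concentric with $D$. Then (4) holds with $P_0=\operatorname{diag}(e^L,e^{-L})$. In the modulus case, $\rho_0,w_0\ge e^{-CL}$.

### Step 2. Linking pairs of towers

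Given stage $k$, set
$$\sigma_k=\frac{\delta_k\rho_kw_k}{C_*N(\delta_k\rho_k)\operatorname{Lip}H_k},\qquad r_k=\frac{\sigma_k}{2\|P_k\|},\qquad\theta_k=\frac{\delta_k^4\,\omega(r_k)}{L}.$$
Since $\|P_k^{-1}\|=\|P_k\|$, the parallelogram $\Delta_*=r_kP_k^{-1}Q$ has diameter at most $\sigma_k$. Apply Lemma 3 to it with $\delta=\delta_k$. For each resulting tile $\Delta=y+\Delta_*$, we have affine charts
$$A_{\Delta,j}:Q\to T^j\Delta,\qquad A_{\Delta,j}(z)=T^j(y+r_kP_k^{-1}z).$$

Let $\psi_k$ be the time-$\theta_k$ map of $Y_{\delta_k,\zeta}$, where $\zeta$ is the centre of $Q$. Define
$$h_k=A_{\Delta,j}\,\psi_k\,A_{\Delta,j}^{-1}\quad\text{on }T^j\Delta\text{ for }a<j\le c,$$
and $h_k=\mathrm{id}$ elsewhere. This is a smooth area-preserving diffeomorphism. Put $H_{k+1}=H_kh_k$.

The new tower system consists of the pairs $(\Delta',b)$, where $\Delta'=A_{\Delta,0}(Q_{\delta_k})$. On $\Delta'$ both $h_k$ and $H_k$ are the identity. The map $h_k$ preserves $T^b\Delta\subset B_k$, so $H_{k+1}=h_k$ there. Hence (4) holds at stage $k+1$, with
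$$P_{k+1}=P_k^{-1}R_{\theta_k}P_k.$$
We also have
$$B_{k+1}\subset B_k,\qquad H_{k+1}(U_{k+1})\subset B_k. \tag{5}$$

We may take $w_{k+1}=r_k/(4\|P_k\|)$. Lemma 3 gives $\frac12(1-4\delta_k)^3\rho_k\le\rho_{k+1}\le\frac12\rho_k$. Since $12\sum\delta_k<\frac12$,
$$2^{-k-1}\rho_0\le\rho_k\le2^{-k}\rho_0. \tag{6}$$
Finally, Lemma 1 gives
$$\tfrac12\theta_k\|P_k\|^2\le\|P_{k+1}\|\le\|P_k\|^2. \tag{7}$$

### Step 3. The diffeomorphisms converge

Put $\Phi_k=T^{-1}h_kTh_k^{-1}$. In the charts, $T^{-1}h_kT$ acts as $\psi_k$ on the levels $a\le j<c$, and $h_k^{-1}$ acts as $\psi_k^{-1}$ on the levels $a<j\le c$. So $\Phi_k$ acts as $\psi_k$ on level $a$, as $\psi_k^{-1}$ on level $c$, and as the identity elsewhere. Moreover,
$$f_{k+1}=f_k\Psi_k,\qquad\text{where }\Psi_k=H_k\Phi_kH_k^{-1}. \tag{8}$$

Levels $a$ and $c$ lie in $U_k$. For $j\in\{a,c\}$, (4) shows that $H_kA_{\Delta,j}$ has constant derivative $r_kI$. It is therefore a homothety from $Q$ onto a square of side $r_k$. So $\Psi_k$ is the time-one map of the field $X_k$ obtained by pushing $\pm\theta_kY_{\delta_k,\zeta}$ forward to these disjoint squares. This field satisfies
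$$\|X_k\|_{C^1}\le \frac{C\delta_k}{L}\,\omega(r_k),\qquad\|D^2X_k\|_\infty\le \frac{C\delta_k}{L}\,\frac{\omega(r_k)}{r_k}.$$

The support of $X_k$ lies in $H_k(U_k)$, which misses $H_k(B_k)=B_k$. By (5), the support of $X_l$ lies in $B_k$ for every $l>k$. So the supports are pairwise disjoint.

By Lemma 2, $f_k$ converges in $C^1$ to the area-preserving diffeomorphism $f=f_0\Psi$. This map is $C^1$-close to $T$ for large $L$, and it is $C^{1,\omega}$ in the modulus case.

### Step 4. The conjugacies converge

The maps $h_k^{\pm1}$ move points by at most $\sigma_k$. Hence
$$\operatorname{dist}_{C^0}(H_{k+1},H_k)\le\sigma_k\operatorname{Lip}H_k\le\delta_k,\qquad\operatorname{dist}_{C^0}(H_{k+1}^{-1},H_k^{-1})\le\sigma_k\le\delta_k.$$
So $H_k$ and $H_k^{-1}$ converge uniformly to mutually inverse area-preserving homeomorphisms $H$ and $H^{-1}$, and $f=HTH^{-1}$.

### Step 5. The exponent is positive

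By (7),
$$2^{-k}\log\|P_k\|\ge L-\sum_{j\ge0}2^{-j-1}\log\frac2{\theta_j}\ge L-C-\log L-\sum_{j\ge0}2^{-j-1}|\log\omega(r_j)|. \tag{9}$$
In the $C^1$ case the last sum is absent. We now bound it in the modulus case.

By (7), $\log\|P_k\|\le2^kL$. Since $\operatorname{Lip}h_k\le C\|P_k\|^2$, we get $\log\operatorname{Lip}H_k\le C2^kL$. By (3) and (6), both $|\log(\delta_k\rho_k)|$ and $\log N(\delta_k\rho_k)$ are at most $C(L+k)$. The definitions in Step 2 then give
$$|\log w_{k+1}|\le|\log w_k|+C2^kL.$$
Summing, we obtain $|\log r_k|\le|\log w_{k+1}|\le C_12^kL$, with $C_1$ independent of $k$ and $L$. By monotonicity of $\Omega$ and $(*)$,
$$\sum_{j\ge0}2^{-j-1}|\log\omega(r_j)|\le\sum_{j\ge0}2^{-j-1}\Omega(2^jC_1L)\le C_1L\int_{C_1L}^\infty\frac{\Omega(s)}{s^2}\,ds=o(L).$$

In both cases, (9) shows that for $L$ large we have $\log\|P_k\|\ge2^{k-1}L$ for all $k$.

On the base of a stage-$k$ tower of height $a$, (4) gives $f_k^a=H_kT^a$, so $Df_k^a=P_k$. The $f_k$-orbit segments are the $H_k$-images of the $T$-orbit segments, and so are disjoint. Lemma 4 and (6) now give
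$$\int\lambda\,dm\ge\rho_0L/4>0.$$
If $T$ is minimal, then $m$ is ergodic for $f$, so the exponents $\pm\lambda$ are almost everywhere constant and nonzero. ∎

## 5. Every non-Hölder modulus in dimension at least three

We now replace the matrices $P_k$ by diffeomorphisms of a two-dimensional fibre. The towers lie in the base, so the scale of the fibre perturbations can be chosen independently of them.

Let $\mathcal G$ be the group of smooth area-preserving diffeomorphisms with compact support in $Q\subset\mathbb T^2$. For $W\in\mathcal G$ put
$$\ell(W)=\int_Q\log\|DW\|,\qquad|W|=\sup\|DW\|=|W^{-1}|.$$
The next lemma links $W$ to $W^{-1}$ at an arbitrary scale $r$, with a cost that does not depend on $r$.

**Lemma 5.** *Let $W\in\mathcal G$, $1/r\in\mathbb N$, $0<\delta\le1/100$ and $0<\theta\le\delta^3$. There is a smooth divergence-free field $Y$, compactly supported in the union of the open squares of the $r$-grid of $Q$, such that*
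$$\|Y\|_{C^1}\le C\theta\delta^{-3},\qquad\|D^2Y\|_\infty\le C\theta\delta^{-3}/r,$$
*and whose time-one map $\psi$ satisfies*
$$\ell(W^{-1}\psi W)\ge2\ell(W)-\log\frac1{\theta\delta}-C\delta\log|W|.$$

*Proof.* Choose $t\in[\theta/2,\theta]$ and $\zeta\in Q$ independently and uniformly. On each grid square, let $Y$ be the push-forward of $tY_{\delta,\zeta}$ by the homothety from $Q$. The norm bounds hold for every choice.

Put $A(z)=DW(W^{-1}z)$ and $u(z)=u(A(z))$. Since $W$ preserves area,
$$\ell(W^{-1}\psi W)=\int_Q\log\|A(\psi z)^{-1}D\psi(z)A(z)\|\,dz. \tag{10}$$

Fix $z$ in the core of a grid square. Then $D\psi(z)=R_t$ and $\psi(z)=z+(R_t-I)(z-\tilde\zeta)$, where $\tilde\zeta$ is uniform in that square. The matrix $R_t-I$ is a similarity with ratio in $[\theta/4,\theta]$. Given $t$, the point $\psi(z)$ is thus uniform in a square of side at least $r\theta/4$, contained in the disc $D_z$ of radius $2r\theta$ about $z$. So the law of $(t,\psi(z))$ is supported in $[\theta/2,\theta]\times D_z$ and has density at most $32/(r^2\theta^3)$.

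For each $z'\in D_z$, the set of $t\in[\theta/2,\theta]$ with $|\det(R_tu(z),u(z'))|<\theta\delta$ has length at most $\pi\theta\delta$. Therefore
$$\mathbb P\big(|\det(R_tu(z),u(\psi z))|<\theta\delta\big)\le C\delta.$$

Let $G$ be the set of core points at which this determinant is at least $\theta\delta$ in absolute value. The cores omit area at most $8\delta$. By Fubini's theorem, $m(Q\setminus G)\le C\delta$ for some choice of $(t,\zeta)$. Fix such a choice.

On $G$, Lemma 1 bounds the integrand of (10) below by
$$\log\|A(\psi z)\|+\log\|A(z)\|+\log(\theta\delta).$$
Off $G$ the integrand is nonnegative. Each of the first two terms has integral $\ell(W)$ over $Q$ and is at most $\log|W|$. Integrating gives the claim. ∎

**Proposition 6.** *Let $d\ge3$ and let $\omega$ be a non-Hölder modulus. There is a volume-preserving $C^{1,\omega}$ diffeomorphism $f$ of $\mathbb T^d$ with $\int\lambda\,dm>0$, such that $f^{n_i}\to\mathrm{id}$ uniformly for some sequence $n_i\ge1$. Moreover $h_{\rm top}(f)=0$.*

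*Proof.* Write $\mathbb T^d=\mathbb T^p\times\mathbb T^2$ with $p=d-2$. Let $\alpha$ be the golden mean, let $T$ be the translation of $\mathbb T^p$ by $(\alpha,0,\dots,0)$, and let $\hat T=T\times\mathrm{id}$. Put $\delta_k=2^{-k}\delta_0$. We choose first $\delta_0$ small, then $L$ large, and last the scales $r_k$.

**Step 1. The base.** Start with one tower $(\Pi,1)$, where $\Pi$ is a small cube centred at $(\frac12,\dots,\frac12)$. Given stage $k$, apply Lemma 3 with $\delta=\delta_k$ and cubes of diameter
$$\sigma_k=\frac{\delta_k\rho_kw_k}{C_*N(\delta_k\rho_k)}.$$
Stage $k+1$ consists of the pairs $(\Delta',b)$, where $\Delta'$ is $\Delta$ shrunk about its centre by the factor $1-4\delta_k$. Then $B_{k+1}\cup U_{k+1}\subset B_k$, so the tops $U_k$ are pairwise disjoint.

For $\delta_0$ small, (6) holds. We may take $w_{k+1}=\sigma_k/(4\sqrt p)$. By (3),
$$|\log\sigma_k|\le C'(k+1)^2, \tag{11}$$
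where $C'$ depends only on $p$ and $\delta_0$. For each tile choose $\beta_\Delta\in C_c^\infty(\Delta,[0,1])$ equal to $1$ on $\Delta'$, with $\|\beta_\Delta\|_{C^2}\le C(\delta_k\sigma_k)^{-2}$.

**Step 2. The fibre.** Fix a nonzero $\phi\in C_c^\infty(0,\frac12)$. Let $V^t\in\mathcal G$ rotate the circle of radius $s$ about the centre of $Q$ by the angle $t\phi(s)$. In polar orthonormal frames, $DV^t$ is a shear of slope $ts\phi'(s)$. So $|V^t|\le1+Ct$, and $\|DV^t\|\ge t/C$ on a fixed annulus. Hence there is an absolute constant $\kappa>0$ such that, for every large $L$, some $W_0=V^{t_0}$ satisfies
$$\log|W_0|\le L-1,\qquad\ell(W_0)\ge\kappa L.$$

For now, let $(r_k)$ be any nonincreasing sequence with $1/r_k\in\mathbb N$ and
$$\sum_k2^{-k}|\log\omega(r_k)|\le1. \tag{12}$$
Put $\theta_k=\delta_k^6\sigma_k^2\omega(r_k)$. Apply Lemma 5 to $(W_k,r_k,\delta_k,\theta_k)$. Call the resulting field $Y_k$ and its flow $\psi_k^t$, and set
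$$W_{k+1}=W_k^{-1}\psi_k^1W_k.$$
For $\delta_0$ small we have $\|Y_k\|_{C^1}\le1$, so $|\psi_k^1|\le e$. By induction, $\log|W_k|\le2^kL-1$. Lemma 5 then gives
$$2^{-k}\ell(W_k)\ge\kappa L-C\delta_0L-\sum_j2^{-j-1}\log\frac1{\theta_j\delta_j}.$$
By (11) and (12), the last sum is bounded in terms of $p$ and $\delta_0$ alone. Fix $\delta_0$ with $C\delta_0\le\kappa/4$, and then fix $L$ large. For every sequence $(r_k)$ as above,
$$\ell(W_k)\ge2^{k-1}\kappa L\quad\text{for all }k. \tag{13}$$

**Step 3. The skew product.** We construct smooth diffeomorphisms $H_k(x,z)=(x,H_{k,x}(z))$, with $H_{k,x}\in\mathcal G$, such that
$$H_{k,x}=\mathrm{id}\ \text{ for }x\in B_k,\qquad H_{k,x}=W_k\ \text{ for }x\in U_k. \tag{14}$$
Take $H_{0,x}=V^{t_0\beta(x)}$, where $\beta$ is a smooth cutoff that equals $1$ on $T\Pi$ and is supported in a small neighbourhood of $T\Pi$ disjoint from $\Pi$.

Given $H_k$, define
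$$g_k(x,z)=\big(x,\psi_k^{\beta_\Delta(T^{-j}x)}(z)\big)\quad\text{for }x\in T^j\Delta,\ a<j\le c,$$
and $g_k=\mathrm{id}$ elsewhere. Put
$$h_k=(\mathrm{id}\times W_k)^{-1}g_k\,(\mathrm{id}\times W_k),\qquad H_{k+1}=H_kh_k.$$
Since $\Delta'\cup T^b\Delta'\subset B_k$ and $\beta_\Delta=1$ on $\Delta'$, (14) holds at stage $k+1$.

Let $f_k=H_k\hat TH_k^{-1}$. The computation that gave (8) shows that $f_{k+1}=f_k\Psi_k$, where $\Psi_k$ is the time-one map of
$$X_k(x,z)=\begin{cases}\big(0,\ \beta_\Delta(T^{-a}x)\,Y_k(z)\big),&x\in T^a\Delta,\\ \big(0,\ -\beta_\Delta(T^{-c}x)\,Y_k(z)\big),&x\in T^c\Delta,\\ 0,&\text{otherwise.}\end{cases}$$
The factors $W_k$ cancel here by (14), because levels $a$ and $c$ lie in $U_k$.

The supports of the $X_k$ lie in the disjoint sets $U_k\times Q$. By the choice of $\theta_k$,
$$\|X_k\|_{C^1}\le C\delta_k\omega(r_k),\qquad\|D^2X_k\|_\infty\le C\delta_k\omega(r_k)/r_k.$$
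By Lemma 2, $f_k$ converges in $C^1$ to a volume-preserving $C^{1,\omega}$ diffeomorphism $f$.

Over the base of a stage-$k$ tower of height $a$, we have $f_k^a(x,z)=(T^ax,W_kz)$. Apply Lemma 4 to the sets $B_k\times\mathbb T^2$. With (6) and (13), it gives $\int\lambda\,dm\ge\rho_0\kappa L/4>0$.

**Step 4. The scales.** The map $g_k$ is the time-one map of a field with $C^1$ norm at most $C$. Hence $\operatorname{Lip}(h_k^{\pm1})\le Ce^{2^{k+1}L}$. So there is an integer $\Lambda\ge2$, *independent of the sequence $(r_k)$*, such that
$$\operatorname{Lip}(H_k^{\pm1})\le\Lambda_k:=\Lambda^{2^k}\quad\text{for all }k.$$

Put $S=5\log\Lambda$. If $2^kS\le s<2^{k+1}S$, then $2^{-k}\Omega(2^kS)\le2S\,\Omega(s)/s$. Since $\omega$ is not Hölder, $\liminf\Omega(s)/s=0$. We can therefore choose $k_1<k_2<\cdots$ with
$$2^{-k_i}\Omega(2^{k_i}S)\le2^{-i-1}.$$
Set $r_k=1$ for $k<k_1$, and $r_k=\Lambda_{k_i}^{-5}$ for $k_i\le k<k_{i+1}$. The sum in (12) is then at most $\sum_i2^{1-k_i}\Omega(2^{k_i}S)\le1$, as required.

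**Step 5. The entropy vanishes.** Let $k=k_i$. Then $f=f_k\Psi_{\ge k}$, where $\Psi_{\ge k}$ is the time-one map of $\sum_{l\ge k}X_l$. This map moves each point within a square of side at most $r_k$. Hence
$$H_k^{-1}fH_k=\hat T\,H_k^{-1}\Psi_{\ge k}H_k$$
is within $2\Lambda_kr_k$ of $\hat T$. Since $\hat T$ is an isometry, $H_k^{-1}f^nH_k$ is within $2n\Lambda_kr_k$ of $\hat T^n$. Therefore
$$\operatorname{dist}_{C^0}(f^n,\mathrm{id})\le\Lambda_k\big(2n\Lambda_kr_k+\|n\alpha\|_{\mathbb Z}\big).$$
Dirichlet's theorem gives $1\le n_i\le\Lambda_k^2$ with $\|n_i\alpha\|_{\mathbb Z}\le\Lambda_k^{-2}$. Thus $\operatorname{dist}_{C^0}(f^{n_i},\mathrm{id})\le3/\Lambda_{k_i}\to0$.

Let $\nu$ be an invariant probability and $\mathcal P$ a finite partition with $\nu$-null boundaries. Then $\nu(P\triangle f^{-n_i}P)\to0$ for each $P\in\mathcal P$, so
$$h_\nu(f,\mathcal P)=H_\nu\Big(\mathcal P\,\Big|\bigvee_{j\ge1}f^{-j}\mathcal P\Big)\le H_\nu(\mathcal P\mid f^{-n_i}\mathcal P)\longrightarrow0.$$
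Such partitions exist with arbitrarily small diameter, so $h_\nu(f)=0$. The variational principle gives $h_{\rm top}(f)=0$. ∎

## 6. Proofs of Theorems B and C

**Examples on any manifold.** Let $d=\dim M$. For $d\ge3$, take $f$ from Proposition 6. For $d=2$, take $f$ from Section 4, applied to the translation by $(\alpha,0)$ with $\alpha$ Diophantine. In both cases $h_{\rm top}(f)=0$ and $\int\lambda\,dm>0$.

The map $H_0$ and all the fields $X_k$ have compact support in $O=\mathbb T\times(0,1)^{d-1}$. Regard them as defined on $\mathbb T\times\mathbb R^{d-1}$. Lemma 2 gives a volume-preserving $C^{1,\omega}$ diffeomorphism of that space. It agrees with $f$ on the invariant set $O$ and equals $(x,y)\mapsto(x+\alpha,y)$ outside $O$.

Compose it with
$$(x,y)\mapsto\big(x-\alpha(1-\eta(y)),\,y\big),$$
where $\eta\in C_c^\infty((-1,2)^{d-1})$ equals $1$ on $[0,1]^{d-1}$. The result has compact support and still equals $f$ on $O$. It rotates each circle $\mathbb T\times\{y\}$ outside $O$. So all its ergodic measures have zero entropy.

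The map
$$(x,y_1,y')\mapsto\varepsilon\big(\sqrt{y_1+2}\;e^{2\pi ix},\,y'\big)$$
embeds $\mathbb T\times(-1,2)^{d-1}$ in a small ball of $\mathbb R^d$, with constant Jacobian. Identify that ball with a chart of $M$ in which $m$ is Lebesgue measure, and extend the diffeomorphism by the identity.

We obtain a volume-preserving $C^{1,\omega}$ diffeomorphism of $M$ with $h_{\rm top}=0<\int\chi\,dm$. Together with Pesin's theorem, this proves Theorem B. It also proves the first assertion of Theorem C.

**Density on surfaces.** Newhouse [Ne] proved that a $C^1$-generic symplectic diffeomorphism of a closed surface is either Anosov or has dense elliptic periodic points. So any map outside the closure of the Anosov maps is $C^1$-approximated by a map $g$ with an elliptic periodic point, say of period $n$.

By the standard $C^1$-small local perturbation with generating functions, we may assume that $g^n$ is a rigid rotation with Diophantine rotation number $\alpha$, in symplectic coordinates on a small disc $D$. We take $D$ so that $D,gD,\dots,g^{n-1}D$ are disjoint. Action-angle coordinates identify an annulus in $D$ with $O=\mathbb T\times(0,1)$, with constant Jacobian. In these coordinates $g^n$ is the translation $T$ by $(\alpha,0)$.

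Take $f$ from Section 4. The map $T^{-1}f$ is supported in $\mathbb T\times[\frac14,\frac34]$ and is arbitrarily $C^1$-close to the identity. Define $\tilde g=g\circ(T^{-1}f)$ on $O$ and $\tilde g=g$ elsewhere. Then $\tilde g$ is $C^1$-close to $g$, and $\tilde g^n=f$ on $O$.

On the orbit of $O$, the normalized area has zero entropy and a positive integral of $\chi$. On the complement, Ruelle's inequality applies. Entropy is affine in the measure, so $h_m(\tilde g)<\int\chi\,dm$. ∎
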